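\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\Rm}{\mathcal R}
\newcommand{\PP}{\mathcal P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Mixed sectional-Ricci curvature flexibility]{Mixed sectional-Ricci curvature flexibility on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
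We show that every closed manifold of dimension at least three carries Riemannian metrics of diameter one whose curvature operator is bounded above by an arbitrarily small positive constant and whose Ricci curvature is arbitrarily negative.
Thus Lohkamp's negative Ricci curvature and Gromov's almost nonpositive sectional curvature can be achieved by a single metric, with no restriction on the topology.
In particular, the obstruction on tori stated by Kloeckner and Sabourau fails in every dimension, whatever the choice of its constants.
\end{abstract}

\maketitle

\section{Introduction}

How far can nonpositive curvature be relaxed before it stops controlling the topology?
For a closed Riemannian $n$-manifold~$M$ with sectional curvature~$K_M$, the classical answers are the following:
\begin{enumerate}
\item if $K_M\le0$, the universal cover of~$M$ is diffeomorphic to~$\R^n$, by the Cartan-Hadamard theorem;
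\item\label{it:FY} the same holds if $-D\le K_M\cdot(\diam M)^2\le\eps(n,D)$, by a theorem of Fukaya and Yamaguchi~\cite{FY91};
\item\label{it:G} the lower bound cannot be dropped: by a construction of Gromov~\cite{Gr78}, worked out by Buser and Gromoll~\cite{BG88}, the $3$-sphere has metrics with $K_M\cdot(\diam M)^2\le\eps$ for every $\eps>0$ (see~\cite{Ba87} for other $3$-manifolds and~\cite{Ga08} for some $4$-manifolds);
\item\label{it:L} negative Ricci curvature imposes no restriction when $n\ge3$, by a theorem of Lohkamp~\cite{Lo94}, preceded in dimension three by the work of Gao and Yau~\cite{GY86}.
\end{enumerate}

Kloeckner and Sabourau~\cite{KS17} asked whether the conditions in~\eqref{it:G} and~\eqref{it:L}, imposed together, recover some of the topological strength of negative curvature.
We show that they do not.
Denote by~$\Rm_M$ the curvature operator, normalized to be the identity on the unit sphere.
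An upper bound on~$\Rm_M$ implies the same bound on~$K_M$.

\begin{theorem}\label{theo:main}
Let $M$ be a closed connected smooth manifold of dimension $n\ge3$.
For every $\eps>0$, there is a Riemannian metric on~$M$ such that
\[
\Rm_M\cdot(\diam M)^2\le\eps\qquad\mbox{and}\qquad\Ric_M\cdot(\diam M)^2\le-1/\eps.
\]
\end{theorem}

The statement is false for surfaces, by the Gauss-Bonnet formula.
By~\eqref{it:FY}, one cannot in general add a lower curvature bound independent of~$\eps$.
Specializing to tori, we obtain the following.

\begin{corollary}\label{coro:tori}
For every $n\ge3$ and all $\eps,\Lambda_n>0$, some Riemannian torus $M=(\T^n,g)$ satisfies
\[
K_M\cdot(\diam M)^2\le\eps\qquad\mbox{and}\qquad\Ric_M\cdot(\diam M)^2\le-(n-1)\Lambda_n\,\eps.
\]
\end{corollary}

This contradicts~\cite[Theorem~1.1]{KS17}.
The proof given there has a gap in Proposition~5.7, where the exponential map of a simply connected manifold with $K\le\rho$ is claimed to be a diffeomorphism on balls of radius $\pi/(2\sqrt\rho)$.
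The Rauch theorem only gives a local diffeomorphism, and the spheres of~\eqref{it:G} show that injectivity can fail.

\medskip

Let us outline the proof.
We build a metric~$g$ with bounded-above curvature together with an almost convex function~$u$, whose Laplacian is large wherever the Ricci curvature of~$g$ is not already very negative.
The final metric is~$e^{2u}g$.
The complement of a solid torus $D^2\times\T^{n-2}$ in~$M$ carries such a structure, in which every point is close to the boundary and the boundary is a large, strongly convex flat torus.
The problem is to fill it in with a \emph{plug}, that is, a solid torus of small diameter whose boundary is large and strongly concave.

We first construct plugs which are concave in one direction.
This is done by induction on the dimension, starting from hyperbolic link complements in~$S^3$ and~$S^4$.
We then gain the other directions one at a time.
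Under an upper curvature bound, making a direction concave takes a definite distance, which ruins the diameter.
We repair it by topologically trivial surgeries along a dense family of totally geodesic tori of codimension two, using the plugs of the previous stage.

\medskip

Several ideas come from earlier work.
Filling a long geodesic with a hemisphere times a short circle, and shortening distances by surgery, go back to Gromov's example~\cite{Gr78,BG88,Ba87}.
Spreading negative Ricci curvature by a conformal change is in the spirit of~\cite{Lo94}.
Changing cone angles by convex warping functions is as in~\cite{GT87}.
Lemma~\ref{lem:standard} is an instance of the local flexibility of~\cite{BH22}.
Relatives of Lemma~\ref{lem:funnel} and of the $1$-handle case of Lemma~\ref{lem:handle} appear, for negative curvature, in~\cite{WZ26}.
In dimension four, we rely on a link found by Ivan\v si\'c~\cite{Iv04,Iv12}.

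\section{Admissible pairs and drilling}

In this section, we introduce the structures used throughout the article and two ways of modifying them.
Fix $n\ge3$ and $\Lambda\ge n$, and set
\[
\kappa=2\Lambda+4n.
\]
Unless otherwise stated, the constants $c$, $C$ and those implicit in~$O(\cdot)$ depend only on $n$ and~$\Lambda$.
We write $S^1_\ell$ for the circle of length~$\ell$.

\begin{definition}
A \emph{pair} on a compact manifold of dimension at most~$n$ consists of a metric~$g$ and a smooth function~$u$ with
\[
\Rm<2\qquad\mbox{and}\qquad\nabla^2u>-g.
\]
It is \emph{admissible} if $\Ric<(\Delta u-\Lambda)\,g$, and \emph{thin} if $\Delta u>\kappa/2$.
Here $\Delta u$ is the trace of~$\nabla^2u$.
The \emph{size} of a pair is the larger of the diameter and $\sup|du|$.
We say that there are \emph{small} pairs of a given kind if their size can be made arbitrarily small.
\end{definition}

Thin pairs are admissible.
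The product of a thin pair with a closed manifold satisfying $\Rm<2$ is thin.
All these conditions are open, and they are convex in the second derivatives of~$(g,u)$ once the $1$-jet is fixed.
We freely add constants to~$u$ when attaching a piece.

\begin{lemma}\label{lem:conformal}
Let $(g,u)$ be an admissible pair on an $n$-manifold with $0\le u\le1$ and $|du|\le1$.
Then $e^{2u}g$ satisfies $\Rm<5$ and $\Ric<-(\Lambda-n)e^{-2}$.
\end{lemma}

\begin{proof}
Let $A=\nabla^2u-du\otimes du+\frac12|du|^2g$, so that $A>-\frac32g$.
The new curvature operator is $e^{-2u}(\Rm-\hat A)$, where $\hat A(x\wedge y)=Ax\wedge y+x\wedge Ay$.
The new Ricci tensor is
\[
\Ric-(\Delta u)g-(n-2)\big(\nabla^2u-du\otimes du+|du|^2g\big)<-(\Lambda-n)g.\qedhere
\]
\end{proof}

Consider a metric $dr^2+\sum_if_i(r)^2h_i$ on the product of an interval with closed manifolds~$(F_i,h_i)$.
Its curvature operator is block diagonal, with blocks
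\begin{equation}\label{eq:warped}
-\frac{f_i''}{f_i},\qquad-\frac{f_i'f_j'}{f_if_j}\quad(i\ne j),\qquad\frac{\Rm_{h_i}-f_i'^2}{f_i^2}.
\end{equation}
The Hessian of a function~$u(r)$ has eigenvalues $u''$ and $u'f_i'/f_i$.

\begin{definition}
A boundary component has a \emph{warped collar} if, near it, the pair is thin and of the above form with $f_i'\ge0$ and $u'>0$.
The collar is \emph{convex} if $r$ increases towards the boundary, and \emph{concave} otherwise.
Its \emph{rates} and its \emph{slope} are the boundary values of the~$f_i'/f_i$ and of~$u'$.
A \emph{product collar} is a convex collar with constant~$f_i$.
A boundary component is a \emph{mirror} if the double of the pair along it is smooth.
\end{definition}

For instance, if $F$ is closed with $\Rm<2$, the \emph{slab} $F\times[-w,w]$ with the product metric and $u=\kappa r^2$ is thin.
It has product collars of slope~$2\kappa w$.
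The \emph{half slab} $F\times[0,w]$ has a mirror at $r=0$.

\begin{lemma}\label{lem:glue}
Consider a convex and a concave collar with the same boundary metric.
Suppose that the rates of the concave collar are at least those of the convex one, and that its slope is strictly larger.
Then their union can be smoothed into a thin warped product.
The change is supported arbitrarily near the junction, and it increases distances and $\sup|du|$ arbitrarily little.
\end{lemma}

\begin{proof}
The union is a warped product with a corner, say at $r=0$, where $u'$ jumps up and no~$f_i'$ jumps down.
Mollify~$u$ at a small scale, with an even kernel which is nonincreasing on~$\R_+$, and patch the result to~$u$ away from the corner.
At each point, either $u''$ becomes as large as we please, or $u'$ is almost unchanged and $u''$ has almost not decreased.
The first case occurs near $r=0$.

Now mollify the~$f_i$ at a much smaller scale.
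Up to arbitrarily small errors, $f_i''$ remains above the smaller of its one-sided values, and $f_i'$ remains above its value on the left, which is nonnegative.
The result is thin by~\eqref{eq:warped}.
\end{proof}

We will use this lemma without comment to attach product collars of small slope to concave collars.

\begin{definition}
An \emph{axis} is a closed connected totally geodesic submanifold~$N$ of codimension two, with a parallel normal frame, along which $\nabla u$ is tangent to~$N$.
We also allow \emph{singular axes}, near which the space is the quotient of such a neighborhood by the half-turn of the normal planes.
Denote by $g_N$ and~$u_N$ the restrictions of $g$ and~$u$ to~$N$, and by $(r,\theta)$ the normal polar coordinates.
\end{definition}

\begin{lemma}\label{lem:standard}
An admissible (resp.\ thin) pair can be changed by a $C^1$-small amount, in an arbitrarily small neighborhood of an axis~$N$, into an admissible (resp.\ thin) pair which near~$N$ equals
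\[
g_0=g_N+dr^2+r^2d\theta^2,\qquad u_0=u_N+\kappa r^2.
\]
\end{lemma}

\begin{proof}
Since $N$ is totally geodesic, we have $\Rm_{g_N}<2$ and $\nabla^2u_N>-g_N$.
Hence $(g_0,u_0)$ is thin.
In Fermi coordinates, $g-g_0$ and $u-u_0$ vanish to second order along~$N$.
For every $\eta>0$, there are cutoff functions~$\chi(r)$ equal to~$1$ near~$0$, with arbitrarily small support, such that $r|\chi'|+r^2|\chi''|\le\eta$.
Consider $(1-\chi)(g,u)+\chi(g_0,u_0)$.
As $\eta$ and the support shrink, its $2$-jets come arbitrarily close to convex combinations of the $2$-jets of the two pairs at points of~$N$.
We conclude by convexity and openness.
\end{proof}

The following operation will be called \emph{drilling}.

\begin{lemma}\label{lem:drill}
Let $N$ be an axis of an admissible (resp.\ thin) pair, and let $\rho\in(0,1)$.
Suppose that the oscillation of~$u_N$ and $|du_N|$ are at most~$c\rho^2$.
Then, for every~$B$ and every sufficiently small~$\delta$, the complement of a tube around~$N$ carries an admissible (resp.\ thin) pair with a concave collar bounded by $N\times S^1_\delta$.
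Its slope is~$\rho/10$, and its rates are $0$ along~$N$ and at least~$B$ along~$S^1_\delta$.

The pair is unchanged away from~$N$.
Each normal disk is replaced by an annulus of diameter at most~$2\rho$.
Distances between the other points are at most doubled, and $\sup|du|$ increases by at most~$\rho$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:standard} and normalize~$u$ so that $|u_N|\le c\rho^2$.
Take $r_0$ much smaller than~$\rho$ and than the radius of the standard neighborhood.
Replace the tube $\{r\le r_0\}$ by $N\times S^1\times[r_0-\rho,r_0]$, with
\[
g=g_N+dr^2+f(r)^2d\theta^2,\qquad u=\chi(r)u_N+v(r).
\]
The functions $f$, $v$ and~$\chi$ continue $r$, $\kappa r^2$ and~$1$ smoothly, and are chosen as follows.

The function $f/f'$ is positive with derivative in~$[0,1]$.
Thus $f$ is convex and $f'/f\ge1/r_0$.
We require $v''\ge-\frac12$ and $\kappa r_0\le v'\le\rho/10$, with $v'=\rho/10$ on the inner half of the interval.
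The cutoff~$\chi$ equals~$1$ on the outer half and vanishes near the inner end.
It satisfies $|\chi''|\le C\rho^{-2}$ and $\chi'^2\le C\rho^{-2}(1-\chi)$.

Clearly, $\Rm<2$.
For $c$ small, we have $\partial_ru\ge\kappa r_0$, so the Hessian of~$u$ in the $\theta$-direction is at least~$\kappa$.
On the orthogonal complement, $g+\nabla^2u$ has diagonal blocks $g_N+\chi\nabla^2u_N\ge(1-\chi)g_N$ and $1+\partial_r^2u\ge\frac12$.
The first inequality is strict when $\chi>0$.
The off-diagonal block $\chi'du_N$ has squared norm at most $\frac14(1-\chi)$.
Hence $\nabla^2u>-g$ and $\Delta u>\kappa-n>\kappa/2$.

The length~$\delta$ of the boundary circle can be made to depend continuously on~$r_0$, and it tends to zero with~$r_0$.
Finally, a path crossing the old tube can be pushed to its boundary at the cost of a factor~$\pi/2$.
\end{proof}

When estimating distances after drilling, we keep the name~$x$ for any point of the annulus over $x\in N$.

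\section{Thin solid tori}

In this section, we fill flat rectangular tori with thin solid tori in which every point is close to the boundary.
The \emph{depth} of a manifold is the maximal distance from a point to its boundary.

\medskip

The quotient of the slab $S^1_\ell\times[-w,w]$ by $(x,r)\mapsto(-x,-r)$ is a flat disk with two cone points of angle~$\pi$.
We call it the \emph{pillow}~$W$.
It is thin, its cone points are singular axes, and it has a product collar bounded by~$S^1_\ell$.
The boundary points $x$ and~$-x$ are at distance at most~$2w$.

\begin{lemma}\label{lem:trefoil}
Let $\iota$ be a reflection of~$S^1_\ell$ and let $w>0$.
For every sufficiently small~$\delta$, the exterior~$E$ of a trefoil knot carries a thin pair with a product collar bounded by $S^1_\ell\times S^1_\delta$, where $S^1_\ell$ is the meridian of the knot.
The depth, $|du|$, and the distance between boundary points lying over $x$ and~$\iota x$ are~$O(w)$.
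\end{lemma}

\begin{proof}
We can assume that $\iota x=-x$.
Apply Lemma~\ref{lem:standard} at one cone point of~$W$.
Near it, the metric is $dr^2+r^2d\theta^2$ with $\theta\in\R/\pi\Z$, and $u=\kappa r^2$.
For a small~$r_0$, replace $\{r\le r_0\}$ by $dr^2+f^2d\theta^2$, $r\in[-r_0/4,r_0]$, where $f$ is convex and equals $\frac23(r+r_0/4)$ near the new center.
Extend~$u$ so that $u''\ge\kappa$ and $u$ is a constant plus a multiple of $(r+r_0/4)^2$ near the center.
This gives a thin orbifold~$W'$ with cone points of orders $2$ and~$3$.

The group $\Z_2*\Z_3$ acts on the universal orbifold cover of~$W'$.
Let its standard generators rotate~$S^1_\delta$ by $\delta/2$ and~$-\delta/3$.
The diagonal action on the product is free.
The quotient~$E$ is Seifert fibered over the disk with exceptional fibers of orders $2$ and~$3$, so it is a trefoil exterior.
Its boundary is the flat torus with lattice spanned by $(0,\delta)$ and $(\ell,\delta/6)$, in coordinates~$(x,z)$.
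The second vector represents~$ab$ in $\pi_1E=\langle a,b\mid a^2=b^{-3}\rangle$.
Filling along it gives a simply connected lens space, so it is the meridian.

In the collar, replace $dx^2+dz^2$ by $dx^2+\big(dz-\lambda(r)\frac{\delta}{6\ell}dx\big)^2$, where $\lambda$ goes from $0$ to~$1$.
The boundary becomes $S^1_\ell\times S^1_\delta$.
In local coordinates, this change tends to zero in~$C^2$ with~$\delta$.
\end{proof}

\begin{lemma}\label{lem:fold}
Let $Y$ be a $3$-manifold with a thin pair and a mirror~$S$, where $S$ is a sphere of revolution whose $O(2)$-symmetry extends to the pair near~$S$.
Let $\sigma\in O(2)$ be a reflection, $\Gamma\subset S$ its fixed circle, and $\iota$ any reflection of~$\Gamma$.
Suppose that the oscillation and the gradient of~$u$ on~$S$ are at most~$c\rho^2$.

Then the manifold obtained by capping~$S$ with a ball carries a thin pair, obtained by identifying each $p\in S$ with~$\sigma p$ and modifying the result near~$\Gamma$.
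The new points are within $O(\rho)$ of~$\Gamma$, each $p\in\Gamma$ is within $O(\rho)$ of~$\iota p$, and $\sup|du|$ increases by~$O(\rho)$.
\end{lemma}

\begin{proof}
The identification produces a space homeomorphic to $Y\cup D^3$, in which $\Gamma$ bounds the embedded disk~$S/\sigma$.
Near this disk, the space is the quotient of the double of~$Y$ by the composition of~$\sigma$ with the mirror reflection.
Therefore $\Gamma$ is a singular axis.

Drill it.
We obtain the connected sum of $Y\cup D^3$ with a solid torus.
The boundary of this solid torus is $\Gamma\times S^1_\delta$, and its first factor bounds a disk.
Attach the manifold~$E$ of Lemma~\ref{lem:trefoil}, with $w$ much smaller than~$\rho$.
Since this first factor is the meridian of the trefoil, the solid torus and~$E$ together form~$S^3$.
\end{proof}

We can now perform Dehn fillings along long slopes.

\begin{lemma}\label{lem:long}
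Let $T$ be a flat $2$-torus whose lattice has a basis $(m,e)$ such that $|m|\ge2\pi$ and $\langle e,m\rangle/|m|^2$ is irrational.
The solid torus with meridian~$m$ carries thin pairs with a product collar bounded by~$T$, whose depth and $\sup|du|$ are arbitrarily small.
\end{lemma}

\begin{proof}
Let $R=|m|/2\pi\ge1$ and let $\gamma\subset T$ be a closed geodesic in the class~$m$.
Apply Lemma~\ref{lem:standard} to the axis $\gamma\times\{0\}$ of the slab $T\times[-w,w]$, and remove a tube of small radius $r_0<w$.
This leaves a concave collar with rates $0$ and~$1/r_0$, and slope~$2\kappa r_0$.
Consider $D^2\times S^1$ with the pair
\[
dr^2+R^2\sin^2(r/R)\,d\zeta^2+a^2\cosh^2(r/r_0)\,d\theta^2,\qquad u=2\kappa r_0^2\log\cosh(r/r_0),
\]
where $0\le r\le\pi R/2$ and $a$ is chosen so that the $\theta$-circles of the boundary have length~$2\pi r_0$.
By~\eqref{eq:warped}, we have $\Rm\le1$, $\nabla^2u\ge0$ and $\Delta u\ge2\kappa$.
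Glue this piece to the drilled slab by Lemma~\ref{lem:glue}, with the $\zeta$-circles parallel to~$\gamma$.

The result is invariant under the reflection in $T\times\{0\}$, extended by $\theta\mapsto-\theta$.
Let $Y$ be one half.
It is obtained from $T\times[0,w]$ by attaching a $2$-handle along~$\gamma$, so it is the desired solid torus minus a ball.
Its mirror~$S$ is a sphere of revolution.
It consists of a flat cylinder lying in $T\times\{0\}$ and of the two disks $D_0=\{\theta=0\}$ and $D_\pi=\{\theta=\pi\}$.

Fix $\eps>0$.
Apply Lemma~\ref{lem:fold} with the reflection~$\sigma$ given on~$D_0$ by $\zeta\mapsto-\zeta$.
Parametrize the diameter $\Gamma\cap D_0$ by $x\in[-\pi R/2,\pi R/2]$ and choose~$\iota$ so that $\iota x=\eps-x$.
Now let $w\to0$.
The oscillation and the gradient of~$u$ on~$Y$ tend to zero, so we can let $\rho\to0$ as well.
Write $p\approx q$ when the distance between $p$ and~$q$ tends to zero, uniformly.

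Points of $D_0$ and~$D_\pi$ with the same coordinates $(r,\zeta)$ are joined by short $\theta$-arcs.
Crossing the cylinder perpendicularly shifts~$\zeta$ by $\tau=\pm2\pi\langle e,m\rangle/|m|^2$, so $\sigma$ acts on~$D_\pi$ by $\zeta\mapsto2\tau-\zeta$.
Using~$\sigma$ on both disks, we get $(r,\zeta)\approx(r,\zeta+2\tau)$ on~$D_0$.
Since $\tau/\pi$ is irrational and does not depend on~$w$, any two points of~$D_0$ with the same~$r$ satisfy $p\approx q$.
On the diameter, this gives
\[
x\approx-x\approx x+\eps.
\]
After at most $\pi R/\eps$ such steps, any point of~$D_0$ is brought within~$O(\eps)$ of the cylinder.
Every point is $\approx$ to a point of~$D_0$ or of the cylinder, and the cylinder is within~$O(w)$ of the boundary.
Hence the depth is $O(\eps)$ for $w$ small.
\end{proof}

Two long fillings can be combined into a short one.

\begin{proposition}\label{prop:thin}
For all $a,b>0$, the solid torus carries thin pairs with a product collar bounded by $S^1_a\times S^1_b$, with meridian~$S^1_a$, whose depth and $\sup|du|$ are arbitrarily small.
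\end{proposition}

\begin{proof}
Take $W\times S^1_b$, where $W$ is a pillow of small width bounded by~$S^1_a$.
Drill its two singular axes, on which $u=0$, with a small~$\rho$.
We obtain the product of a pair of pants with a circle~$\phi$.
Orient the inner boundary curves $\mu_1,\mu_2$ of the pair of pants, both of length~$\delta$, so that $\mu_1+\mu_2$ is homologous to~$S^1_a$.

Choose an integer $q\ge2\pi/b$, and choose~$\delta$ so that $qb^2/(\delta^2+q^2b^2)$ is irrational.
Fill the inner tori along $\mu_1+q\phi$ and $\mu_2-q\phi$ by Lemma~\ref{lem:long}.
Twisting along a vertical annulus which joins the inner tori takes these slopes to $\mu_1$ and~$\mu_2$, and fixes the outer boundary.
Thus the result is a solid torus with meridian~$S^1_a$.
\end{proof}

Multiplying by a flat torus, we obtain thin fillings of arbitrarily small depth for every flat product of $n-1$ circles, with any of the circles as meridian.
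We call them \emph{thin fillings}.

\section{Plugs}\label{sec:plugs}

Relying on the previous section, we construct solid tori of small diameter with a prescribed concave boundary.

\begin{definition}
A \emph{box} is a flat product of circles.
A \emph{plug} is a compact connected $n$-manifold with an admissible pair, all of whose boundary components have concave collars.
A \emph{solid plug} is a plug diffeomorphic to $D^2\times\T^{n-2}$ and bounded by a box, compatibly with the product structures.
The circle~$\partial D^2$ is its \emph{meridian}.
For $1\le k\le n-1$, consider the following property.
\begin{itemize}
\item[$(\PP_k)$] For every $\eps>0$, there is $\beta>0$ such that, for every~$B$, every box of dimension $n-1$ bounds a solid plug of size at most~$\eps$, with the first circle as meridian, with slope at least~$\beta$, and with rates at least~$B$ along the first $k$ circles.
\end{itemize}
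\end{definition}

Our goal in this section is~$(\PP_1)$.
We first show that the shape of the box is irrelevant.

\begin{lemma}\label{lem:side}
Let $V$ be a solid plug of size at most $\eps<1$, whose meridian is the $i$-th circle of its box.
\begin{enumerate}
\item There is a plug $\T^{n-2}\times S^1\times[0,1]$ of size~$O(\eps)$, bounded by two boxes which differ from~$\partial V$ only by the length of the $i$-th circle.
\item For all $\ell$, $B$ and~$j$, there is a solid plug of size~$O(\eps)$ with the $j$-th circle as meridian, whose box is obtained from~$\partial V$ by giving length~$\ell$ to the $i$-th circle.
Its slope is~$\eps/10$, and its rate along the $i$-th circle is at least~$B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Attach to~$V$ the product $W\times\T^{n-2}$, where $W$ is a pillow of small width bounded by the meridian.
This gives $S^2\times\T^{n-2}$ with two singular axes.
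Drilling them with $\rho=\eps$ proves~(1).
The two new circles can be given any sufficiently small lengths $\delta_1$ and~$\delta_2$.

For~(2), take $\delta_1=\ell/J$ and $\delta_2\le\eps/J$ for a large integer~$J$.
Pass to the cyclic cover of degree~$J$ in the direction of~$S^1$.
A circle of length~$\delta_2$ in the second boundary component has a connected preimage, of length at most~$\eps$.
Every point of the cover is within~$O(\eps)$ of this preimage, so the cover has size~$O(\eps)$.
Close its second boundary component by a thin filling with the $j$-th circle as meridian.
\end{proof}

We start from two hyperbolic manifolds.
The complement of the Whitehead link in~$S^3$ has a complete hyperbolic metric of finite volume~\cite{Th}.
By a theorem of Ivan\v si\'c~\cite{Iv04,Iv12}, see also~\cite[Theorem~1]{Ma24}, so does the complement of a certain link of five smooth $2$-tori in the standard~$S^4$.
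In both cases, the cusp sections are tori.

These manifolds give small plugs bounded by small boxes, with sides in any prescribed bases of the cusp groups.
Indeed, far in the cusps, deform the flat sections slowly into cubes, keeping $\Rm\le-\frac12$.
Truncate, and scale the metric by~$B^{-2}$.
Then prolong each cusp by a length~$3\kappa/B$.
Let $u$ be constant on the truncated part, and let its slope rise to~$\kappa/B$ along the added parts, with $u''\ge-\frac12$.
For large~$B$, this is a plug of size~$O(1/B)$.

\begin{proposition}\label{prop:exist}
There are small solid plugs in every dimension $n\ge3$.
\end{proposition}

\begin{proof}
\emph{Dimension three.}
Close one cusp of the Whitehead link by a thin filling along its meridian.
The result is the exterior of an unknot.

\medskip

\emph{Dimension four.}
Close four cusps of the Ivan\v si\'c link by thin fillings along their meridians.
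We obtain a small plug~$A$, which is the exterior of a torus in~$S^4$.
It is bounded by a small box $S^1_a\times S^1_b\times S^1_d$, where $S^1_a$ is the meridian of the torus.

Carry out the construction of Proposition~\ref{prop:thin} for $S^1_a\times S^1_b$, but omit Lemma~\ref{lem:fold} in one of the two long fillings.
Let $w$ be the width of the slab used in that filling.
This gives a thin pair on a solid torus minus a ball, say~$Y$, with a mirror sphere~$S$.
The manifold $A\cup(Y\times S^1_d)$ is the exterior of a circle in~$S^4$.
Hence it is diffeomorphic to $S^2\times D^2$, with the spheres $S\times\{y\}$ as fibers.

In its double, two such spheres are disjoint axes.
Drill them.
We obtain a plug diffeomorphic to $S^2\times S^1\times[0,1]$, bounded by two copies of $S\times S^1_\delta$.
Attach to each of them the product of a half slab over~$S$ with~$S^1_\delta$.

To the first half slab, apply Lemma~\ref{lem:fold} with the reflections $\sigma$ and~$\iota$ used in Lemma~\ref{lem:long}.
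The manifold becomes $D^3\times S^1$.
Since every diffeomorphism of $S^2\times S^1$ extends to $D^3\times S^1$, see~\cite{Gl62}, the product structure of the remaining boundary is the standard one.
In the second half slab, only identify $p$ with~$\sigma p$ on the mirror.
We obtain $S^3\times S^1$ with a singular axis $\Gamma\times S^1_\delta$, where $\Gamma$ is unknotted.
Drilling this axis gives a solid plug.

Let $w\to0$.
The oscillation and the gradient of~$u$ on~$S$ tend to zero, so all the parameters~$\rho$ used after the construction of~$Y$ can tend to zero too.
The last paragraph of the proof of Lemma~\ref{lem:long} used only the short $\theta$-arcs and the identifications $\sigma$ and~$\iota$, all of which are present here.
Thus every point of~$S$ is close to the cylinder of~$S$, hence to both copies of~$A$.
As $d$ is small, every other point is close to~$S$ or to a copy of~$A$.
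The plug is therefore small.

\medskip

\emph{Dimension $n\ge5$.}
By induction and Lemma~\ref{lem:side}.(1), there is a small plug of dimension $n-2$ diffeomorphic to $[0,1]\times\T^{n-3}$.
Attach half slabs to obtain a small admissible pair on $Z=[0,1]\times\T^{n-3}$ with two mirrors.
Let $P$ be a pair of pants with geodesic boundary $a_1\cup a_2\cup a_3$, of very negative constant curvature and small diameter.
The product pair on $P\times Z$ is admissible.

The double of $P\times Z$ along its whole boundary is the quotient of the product of the doubles of $P$ and~$Z$ by the diagonal reflection.
Its six corners $a_i\times\{t\}\times\T^{n-3}$, where $t=0,1$, are singular axes.
They are boxes, and $u$ is constant on each of them.
Drill them all, and close those with $t=1$ by thin fillings along their meridians.

The double of $P\times[0,1]$ is the union of $P\times S^1$ and three solid tori with cores $a_i\times\{0\}$.
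So we are left with a small plug diffeomorphic to $P\times S^1\times\T^{n-3}$, whose boundary boxes are the products $a_i\times S^1\times\T^{n-3}$.
Close the third by a thin filling with meridian~$a_3$, and the second by a thin filling with meridian~$S^1$.
The result is a solid plug.
\end{proof}

\begin{corollary}\label{coro:P1}
Property $(\PP_1)$ holds.
\end{corollary}

\begin{proof}
Start from a small solid plug.
Apply Lemma~\ref{lem:side}.(2) to each circle in turn, and end with the first circle, which we keep as meridian.
\end{proof}

\section{Convex blocks}

In this section, we show that $(\PP_k)$ allows us to close up manifolds of dimension $k+1$ with any topology.

\begin{definition}
A \emph{convex block} is a compact manifold~$Y$ with a thin pair and a distinguished union~$\partial_+Y$ of boundary components.
We require that $\partial_+Y$ be strictly convex, and that $u$ be constant on it with positive outward derivative.
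\end{definition}

\begin{lemma}\label{lem:funnel}
Let $Y$ be a convex block with $|du|\le\beta$ on~$\partial_+Y$, and let $h$ be any metric on~$\partial_+Y$.
For every sufficiently large~$B$, the thin pair extends to a collar of width~$11\beta$, on which $|du|\le3\beta$.
The extension ends with a convex collar $dt^2+f(t)^2h$, with $f\ge1$, of rate~$B$ and slope~$\kappa/B$.
\end{lemma}

\begin{proof}
Extend the pair slightly beyond~$\partial_+Y$, in normal coordinates $dt^2+g_t$ with $0\le t\le2\tau$.
For $\tau$ small, the shape operators~$A_t$ of the levels are positive.
Normalizing $u=0$ at $t=0$, we also have $u\le\frac32\beta t$.
The function $v(t)=2\beta(t-\tau/10)+\kappa t^2$ gives a thin pair with the same metric.
It is smaller than~$u$ at $t=0$ and larger at $t=\tau$.
The Hessian of a regularized maximum dominates a convex combination of the two Hessians.
So we can assume that $u=v(t)$ for $t\ge\tau$, with $v'\le3\beta$.

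Extend the family~$g_t$ to $[0,11\beta]$, so that it equals~$h$ near the end.
Consider $dt^2+f^2g_t$, where $f=1$ on $[0,\tau]$, and $f'/f$ is nondecreasing and equals~$B$ for $t\ge2\tau$.
For $t\le2\tau$, the Riccati, Codazzi and Gauss equations show that the three blocks of the curvature operator become
\begin{gather*}
\Rm_{\rm rad}-2\frac{f'}fA_t-\frac{f''}f,\qquad f^{-1}\Rm_{\rm mix},\\
f^{-2}(\Rm_{\tan}+A_t\wedge A_t)-\Big(A_t+\frac{f'}f\Big)\wedge\Big(A_t+\frac{f'}f\Big).
\end{gather*}
Hence the new operator is at most $D\Rm D$, where $D=\operatorname{diag}(1,f^{-1})$, and so it is less than~$2$.
The eigenvalues of the Hessian of~$v$ do not decrease.

For $t\ge2\tau$, the curvature operator is $-B^2+O(B)$ and the shape operators are $B+O(1)$, with constants depending on the family~$g_t$.
On this interval, let $v'$ decrease to~$\kappa/B$ with $v''\ge-\frac12$.
For large~$B$, the pair is thin.
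\end{proof}

\begin{lemma}\label{lem:handle}
Let $Y$ be an $m$-dimensional convex block with $|du|\le\beta$ on~$\partial_+Y$, and let $1\le j\le m-1$.
Let $Q$ be a compact $j$-manifold whose boundary is a union of spheres, embedded in~$\partial_+Y$ with a framing.
For every sufficiently large~$B$, the pair extends to a convex block structure on $Y\cup(Q\times D^{m-j})$.
The added part consists of a collar as in Lemma~\ref{lem:funnel} and of a region where $|du|$, the oscillation of~$u$, the distance to the new boundary and the diameters of the disks~$D^{m-j}$ are~$O(1/B)$.

Suppose moreover that $j=m-1$ and that $\partial Q$ bounds a hypersurface $H\subset Y$, which is the fixed set of a reflection of the pair defined near~$H$.
Then the closed hypersurface $H\cup Q$ can be assumed to have the same property.
\end{lemma}

\begin{proof}
Choose~$h$ so that each attaching sphere has a framed neighborhood isometric to a neighborhood of a great sphere~$S^{j-1}$ in the unit sphere~$S^{m-1}$.
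Apply Lemma~\ref{lem:funnel}.
Using Lemma~\ref{lem:glue}, continue with
\[
dt^2+B^{-2}\sinh^2(Bt)\,h,\qquad u=2\kappa B^{-2}\log\cosh(Bt),\qquad t\ge t_0.
\]
Here $t_0$ is determined by the boundary metric, and $\sinh(Bt_0)\ge B$.

Multiply lengths by~$B$.
Near an attaching sphere, the collar is now a sector of~$\HH^m$ around a totally geodesic~$\HH^j$.
Let $r$ be the distance to~$\HH^j$, and let $s$ be the distance from the origin to the foot point.
Then
\[
g=g_{\HH^{m-j}}+\cosh^2r\;g_{\HH^j},\qquad\cosh(Bt)=\cosh r\cosh s.
\]
Set $s_0=Bt_0+1$.
On $\{s\ge s_0\}$, we have $t>t_0$, and the angle~$\alpha$ with~$\HH^j$ at the origin satisfies $\cos\alpha\ge\tanh s_0$.
So this set lies in the sector when $B$ is large.
All further changes take place inside it.

Let $\eta=1/(4\kappa)$ and $s_1=s_0+3/\eta$.
Replace the parts $\{s\ge s_1\}$ of the spaces~$\HH^j$ by a copy of~$Q$ with $\Rm<2$ in the original scale.
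To do so, continue the radius function~$f\ge1$ of the spheres, in the original scale, with $f'\ge0$ and $f''>-2f$ until it becomes constant.
The final value can be arbitrarily large.
It then suffices to attach a large metric on~$Q$ which is a round cylinder near the boundary.
Keep the above formula for~$g$, with this new core in place of~$\HH^j$.
Its curvature operator equals~$-1$ except on the bivectors of the core, where it is $(\Rm_{\rm core}-\sinh^2r)/\cosh^2r$.
Thus $\Rm<2$ in the original scale.

Choose a function~$\chi(s)$ on the core which equals $\log\cosh s$ for $s\le s_0+1$ and is constant for $s\ge s_1$, with $0\le\chi'\le1$ and $\chi''\ge-\eta$.
Extend $\log\cosh(Bt)$ by
\[
\varphi=\log\cosh r+\chi,
\]
and set $u=2\kappa B^{-2}\varphi$.
We have $|d\varphi|\le1$.
In the unit directions of $r$ and~$s$, the Hessian of~$\varphi$ is
\[
\begin{pmatrix}\sech^2r&-\chi'\tanh r\sech r\\-\chi'\tanh r\sech r&\tanh^2r+\chi''\sech^2r\end{pmatrix}.
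\]
This matrix is at least~$-\eta$ and has trace at least $1-\eta$.
The other eigenvalues are nonnegative.
Hence the pair is thin.

The new block is $\{\varphi\le s_1+1\}$.
Over $\{s\ge s_0\}$, it is a disk bundle whose radius~$r$ is bounded in terms of~$\eta$ and satisfies $\cosh r\ge e$.
The Hessian of $F=e^\varphi$ has no mixed terms.
It equals~$F$ in the directions of~$\HH^{m-j}$ and is at least $F(\sinh^2r-\eta)/\cosh^2r$ in those of the core.
So this part of the boundary is strictly convex.
The rest of the boundary is a level of~$t$, which is strictly convex too.
The estimates follow by scaling back.

For the last assertion, choose~$h$, the extension of the pair and the family~$g_t$ of Lemma~\ref{lem:funnel} invariant under the reflection near~$\partial H$.
The reflection then extends to the handle by the reflection of~$\HH^1$.
\end{proof}

\begin{proposition}\label{prop:close}
Assume $(\PP_k)$.
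Let $Y$ be a convex block of dimension $k+1$ with $|du|\le\beta$ on~$\partial_+Y$.
Let $X$ be a compact manifold without closed components, with $\partial X=\partial_+Y$, and let $T$ be a box of dimension $n-1-k$.
Then the pair on $Y\times T$ extends to an admissible pair on $(Y\cup X)\times T$, for which each component of $X\times T$ has size~$O(\beta)$.
\end{proposition}

\begin{proof}
Remove a solid torus $D^2\times\T^{k-1}$ from a ball in each component of~$X$.
What remains is obtained from~$\partial_+Y$ by attaching handles of indices between $1$ and~$k$.
Attach them one at a time by Lemma~\ref{lem:handle}.
Taking the successive parameters~$B$ large, we ensure that all the added points are within~$O(\beta)$ of the last boundary, and that $|du|=O(\beta)$ there.

Let $\beta'$ be the slope given by~$(\PP_k)$ for the size~$\beta$.
Apply Lemma~\ref{lem:funnel} with a box metric~$h$ and with $\kappa/B<\beta'$.
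After multiplication by~$T$, each new boundary component is a box with a convex collar.
Its rates are $B$ along the first $k$ circles and~$0$ along the others.
By~$(\PP_k)$ and Lemma~\ref{lem:glue}, we can close it with a solid plug of size at most~$\beta$.
\end{proof}

As a first application, we can undo the drilling of a torus with an arbitrary metric, and make it small in the process.

\begin{lemma}\label{lem:refill}
Assume $(\PP_k)$ with $k\le n-2$.
Let $N$ be a $k$-torus with any metric~$g_N$ such that $\Rm<2$, and let $S^1_\delta\times T'$ be a box of dimension $n-1-k$.
Then $N\times D^2\times T'$ carries small admissible pairs with a product collar bounded by $N\times S^1_\delta\times T'$.
\end{lemma}

\begin{proof}
Let $g_0$ be a box metric on~$N$.
Take two copies of $N\times[-w,w]$, with $u=\kappa r^2$ and with the metrics $dr^2+f^2g_N$ and $dr^2+f^2g_0$.
Here $f$ is convex, $f=1$ for $r\le0$, and $f'(w)>0$.
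Their union is a convex block with $\partial_+=\{r=w\}$.
Apply Proposition~\ref{prop:close} with $X=N\times[0,1]$ and $T=S^1_\delta\times T'$.
We obtain a pair of size~$O(w)$ on the product of $N\times T$ with an interval, with two product collars.
The end carrying~$g_0$ is a box.
For $w$ small, Corollary~\ref{coro:P1} closes it by a small solid plug with meridian~$S^1_\delta$.
\end{proof}

\section{Concavity in all directions}

In this section, we pass from $(\PP_k)$ to~$(\PP_{k+1})$ and derive the main theorem.

\medskip

We need two facts about hyperbolic space.
Use the upper half-space model of~$\HH^{k+1}$, with height~$z$ and Busemann function $b=-\log z$.
For a point~$p$, let $H_p$ be the hyperplane whose highest point is~$p$.

\begin{lemma}\label{lem:sym}
For every $\eta>0$, there is $R_0$ with the following property.
The function~$b$ can be changed within distance~$R_0$ of~$H_p$ into a function~$\tilde b$ which is invariant, near~$H_p$, under the reflection in~$H_p$, and which satisfies
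\[
|\tilde b-b|\le R_0,\qquad|d\tilde b|\le1+C\eta,\qquad\nabla^2\tilde b\ge-C\eta,\qquad\Delta\tilde b\ge k-C\eta.
\]
Moreover, $\tilde b-b$ tends to zero in~$C^2$ far from~$p$.
\end{lemma}

\begin{proof}
Let $b^*$ be the reflection of~$b$ and let $d$ be the signed distance to~$H_p$.
Choose $\lambda:\R_+\to[0,\frac12]$ equal to~$\frac12$ on $[0,1]$ and to~$0$ beyond some~$R_0$, with $(1+x)(|\lambda'|+|\lambda''|)\le\eta$.
Set
\[
\tilde b=b+\lambda(|d|)\,(b^*-b).
\]
We have $|b^*-b|\le2|d|$, $|\nabla(b^*-b)|\le2$ and $|\nabla^2d|\le1$.
Hence the first two derivatives of~$\tilde b$ differ by at most~$C\eta$ from a convex combination of those of $b$ and~$b^*$.
Both of these functions are convex, with unit gradient and Laplacian~$k$.

If $s$ is the distance from~$p$ to the foot point on~$H_p$, then $e^{b-b(p)}$ and $e^{b^*-b(p)}$ are equal to $\cosh d\cosh s\pm\sinh d$.
This gives the last assertion.
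\end{proof}

\begin{lemma}\label{lem:dense}
If $q$ is at least as high as~$p$ and $d(H_p,H_q)\le2R_0$, then $d(p,H_q)$ is bounded in terms of~$R_0$.
\end{lemma}

\begin{proof}
Scale so that $p$ has height~$1$.
Then $H_q$ is a Euclidean hemisphere of radius at least~$1$, which passes within Euclidean distance $e^{2R_0}+2$ of~$p$.
So it contains a point of height~$1$ at bounded Euclidean distance from~$p$.
\end{proof}

The following step is the heart of the argument.

\begin{proposition}\label{prop:step}
For $1\le k\le n-2$, property $(\PP_k)$ implies $(\PP_{k+1})$.
\end{proposition}

\begin{proof}
Fix $\eps\in(0,1)$, a rate~$B_0$ and a box $(\T^k,h)\times S^1_\ell\times T'$.
We construct a solid plug bounded by this box, of size~$O(\eps)$ and slope~$\eps/10$, with rates at least~$B_0$ along $\T^k\times S^1_\ell$.

Choose a function~$f$ on~$\R_+$ which is constant on $[2,\infty)$, with
\[
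f(0)=1,\qquad f'(0)\ge B_0,\qquad f'\ge0,\qquad f''>-2f.
\]
A smoothing of a multiple of $\sin(t+t_0)$, stopped at its maximum, will do.
Fix $\eta$ so small that $\kappa C\eta\le\frac12$ in Lemma~\ref{lem:sym}.
All of this is done before choosing the large number $B\ge B_0$ below.

\medskip

\emph{A cusp with many mirrors.}
Consider the cusp $\T^k\times\R_+$ with the metric $dt^2+e^{2Bt}h$.
After multiplying lengths by~$B$, it is hyperbolic, with Busemann function $b=Bt$.
In this scale, take a finite $1$-dense subset of $\T^k\times[\eps,2]$, ordered by increasing~$t$.
Go through its points~$p$ in order, and keep~$H_p$ if it is at distance more than~$2R_0$ from the hyperplanes already kept.
Denote by~$H_i$ the hyperplanes obtained.

For large~$B$, their $R_0$-neighborhoods are embedded, disjoint, and contained in $\{t>\eps/2\}$.
By Lemma~\ref{lem:dense}, their union is $O(1/B)$-dense in $\T^k\times[\eps,2]$ in the original scale.
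Modify~$b$ into~$\tilde b$ near each of them by Lemma~\ref{lem:sym}, and set $u=\kappa B^{-2}\tilde b$ for $t\ge\eps/2$.
On $[0,\eps/2]$, let $u$ be a function of~$t$ whose slope decreases from $\eps/10$ to~$\kappa/B$, with $u''\ge-\frac12$.
Then
\begin{equation}\label{eq:margin}
\nabla^2u\ge-\tfrac12g\qquad\mbox{and}\qquad\Delta u\ge\kappa-\tfrac12.
\end{equation}
The level $\{\tilde b=B(2+\eps)\}$ is far from the highest points of the~$H_i$ in the hyperbolic scale.
So it is $C^2$-close to a horospherical torus, and it bounds a convex block $Y_0\cong\T^k\times[0,1]$.
Every point of~$Y_0$ is within~$O(\eps)$ of one of the disks $H_i\cap Y_0$.

\medskip

\emph{Closing up.}
Regard~$Y_0$ as a collar of the boundary $\{t=0\}$ in $V=D^2\times\T^{k-1}$.
The disks $H_i\cap Y_0$ extend to disjoint spheres in~$V$, by adding their mirror images in a second collar.
Take the connected sum of each sphere with a small $k$-torus lying outside~$Y_0$.
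We obtain disjoint two-sided tori $N_i=(H_i\cap Y_0)\cup Q_i$.

Attach the handles $Q_i\times D^1$ to~$Y_0$ by Lemma~\ref{lem:handle}, with a parameter~$B_1$ much larger than~$B$.
In the resulting block~$Y_1$, each~$N_i$ is the fixed set of a local reflection of the pair.
Let $X$ be the closure of $V\setminus Y_1$.
Apply Proposition~\ref{prop:close} with $T=S^1_{\ell f(2)}\times T'$.
This gives an admissible pair on $V\times T$.

Each component of $X\times T$ has size~$O(1/B_1)$, and the handles can be crossed by paths of length~$O(1/B_1)$.
The union of~$X$ and the handles is connected, and the number of components of~$X$ does not depend on~$B_1$.
Thus, for $B_1$ large, all of $X\times T$ has diameter at most~$\eps$.
The points of $(Y_1\setminus Y_0)\times T$ are within~$O(1/B)$ of it.

\medskip

\emph{Making the next circle concave.}
On $Y_0\times T$, replace the metric by
\[
dt^2+e^{2Bt}h+f(t)^2dy^2+g_{T'},\qquad y\in\R/\ell\Z.
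\]
This changes nothing for $t\ge2$.
By~\eqref{eq:warped}, we still have $\Rm<2$.
The Hessian of~$u$ gains the eigenvalue $\partial_tu\cdot f'/f$.
It is nonnegative for $t\le\eps/2$, and tends to zero as $B\to\infty$ elsewhere.
By~\eqref{eq:margin}, the pair remains thin on $Y_0\times T$.
We now have a solid plug with the required boundary, slope and rates, but its diameter is not small.

\medskip

\emph{Shortening.}
Choose finitely many points~$y_j$ which are $\eps$-dense in the circle of length~$\ell f(2)$.
The submanifolds $N_i\times\{y_j\}\times T'$ are disjoint axes.
Indeed, the levels of~$y$ are totally geodesic, $u$ does not depend on~$y$, and $N_i$ is fixed by a local reflection.
The oscillation and the gradient of~$u$ on them are~$O(1/B)$.
So for large~$B$, we can drill them all with $\rho=\eps$.

Fill each one back with the manifold $N_i\times D^2\times T'$ of Lemma~\ref{lem:refill}, taking its size at most~$\eps$ and less than~$\rho/10$.
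This does not change the topology.
Each axis has now become a set of diameter~$O(\eps)$, which comes within~$O(\eps)$ of $X\times T$ along~$Q_i$.
Every point of $Y_0\times T$ is within~$O(\eps)$ of one of these sets.
Hence the plug has size~$O(\eps)$.
\end{proof}

We are now in a position to prove Theorem~\ref{theo:main}, in the following normalization.

\begin{theorem}
Every closed connected manifold~$M$ of dimension $n\ge3$ carries, for every $\eps>0$, a metric of diameter one with $\Rm\le\eps$ and $\Ric\le-1/\eps$.
\end{theorem}

\begin{proof}
Fix $d\in(0,\frac12)$ with $405\,d^2\le\eps$, and then $\Lambda$ with $(\Lambda-n)e^{-2}d^2\ge1/\eps$.
By Corollary~\ref{coro:P1} and Proposition~\ref{prop:step}, property $(\PP_{n-1})$ holds.

Let $Y$ be a ball of radius~$d$ in the $n$-space of constant curvature~$-B^2$, with $u=\kappa B^{-2}\log\cosh(Bt)$, where $t$ is the distance to the center.
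This is a convex block with $|du|\le\kappa/B$.
Apply Proposition~\ref{prop:close}, where $X$ is the complement of an open ball in~$M$ and $T$ is a point.
For large~$B$, we obtain an admissible pair on~$M$ with $|du|\le d$ and with diameter between $d$ and~$3d$.
We can normalize~$u$ so that $0\le u\le1$.

The metric $e^{2u}g$ has diameter between $d$ and~$9d$.
By Lemma~\ref{lem:conformal}, it satisfies
\[
\Rm\cdot(\diam M)^2\le405\,d^2\le\eps,\qquad\Ric\cdot(\diam M)^2\le-(\Lambda-n)e^{-2}d^2\le-1/\eps.
\]
It remains to scale it to diameter one.
\end{proof}

Corollary~\ref{coro:tori} follows by applying Theorem~\ref{theo:main} to~$\T^n$, with $\eps$ replaced by the smaller of $\eps$ and $1/((n-1)\Lambda_n\eps)$.

\end{document}
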